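\documentclass[leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Fractional Schr\"odinger operators and thick sets]{Unique continuation from thick sets for fractional Schr\"odinger operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Logvinenko--Sereda inequality for $(-\Delta)^{\alpha/2}+V$ on $\R^n$, for every order $0<\alpha<2$ and every bounded potential. This answers a question of Green and Kleinhenz. The proof goes through a local Remez inequality, which also removes the restriction $\alpha\ge 1/2$ from the theorems on strong unique continuation and on unique continuation from sets of positive measure.
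\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge1$ and $0<\alpha<2$, and let $\Lambda=(-\Delta)^{\alpha/2}$ be the fractional Laplacian on $\R^n$.
A measurable set $E\subset\R^n$ is $(\gamma,L)$-thick, where $0<\gamma\le1$ and $L>0$, if
\[
|E\cap(x+[0,L]^n)|\ge\gamma L^n \qquad\text{for all }x\in\R^n.
\]
It is thick if this holds for some $\gamma$ and $L$.
We study how small an approximate eigenfunction of $\Lambda+V$ can be on a thick set.
Unless stated otherwise, constants depend only on $n$ and $\alpha$.

When $V=0$, the answer is contained in the theorem of Logvinenko--Sereda \cite{LS}.
In the form proved by Kovrijkine \cite{K}, it says that
\begin{equation}\label{kov}
\|u\|_{L^2(\R^n)}\le (2/\gamma)^{C(1+L\mu)}\|u\|_{L^2(E)}
\end{equation}
if $\hat u$ is supported in a ball of radius $\mu$.
This is a statement about entire functions, and a rough potential destroys analyticity.
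For the ordinary Laplacian, elliptic unique continuation can be used instead, and Le Balc'h--Martin \cite{LM} obtained spectral inequalities from thick sets for all bounded potentials.
Our first theorem treats the nonlocal operators.

\begin{Theorem}\label{thick}
Let $E$ be $(\gamma,L)$-thick and let $V\in L^\infty(\R^n)$ be complex-valued. Then every $u\in H^\alpha(\R^n)$ satisfies
\[
\|u\|_{L^2(\R^n)}\le (2/\gamma)^{C(1+L^2\|V\|_\infty^{2/\alpha})}
\Big(\|u\|_{L^2(E)}+L^\alpha\|(\Lambda+V)u\|_{L^2(\R^n)}\Big).
\]
\end{Theorem}

Thickness is necessary for an inequality of this form, even when $V=0$.
Indeed, if $E$ is not thick, there are cubes of side $j$ in which $E$ has density at most $1/j$, and bump functions adapted to these cubes violate the inequality as $j\to\infty$.
As in \eqref{kov}, the constant is polynomial in $1/\gamma$.
We do not claim that its dependence on $\|V\|_\infty$ is optimal.

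Replacing $V$ by $V-\lambda$ gives the following.

\begin{Corollary}\label{res}
Let $E$ be thick, let $V\in L^\infty(\R^n)$ be real, and fix $\lambda_0>0$. Set $H=\Lambda+V$.
There is a constant $C_*$, depending also on these data, such that
\begin{equation}\label{lowfreq}
\|u\|_{L^2(\R^n)}\le C_*\big(\|u\|_{L^2(E)}+\|(H-\lambda)u\|_{L^2(\R^n)}\big)
\end{equation}
for $u\in H^\alpha(\R^n)$ and $|\lambda|\le\lambda_0$.
In particular, $\|u\|_{L^2(\R^n)}\le 2C_*\|u\|_{L^2(E)}$ on the spectral subspace of $H$ for any subinterval of $[-\lambda_0,\lambda_0]$ of length at most $1/C_*$.
\end{Corollary}

Green--Kleinhenz \cite[Section 2]{GK} raised the low frequency estimate \eqref{lowfreq} as an open problem for $1<\alpha<2$.
Their motivation was observability.
Let $a:\R^n\to[0,1]$ be uniformly continuous, and suppose that its averages over all sufficiently long line segments are bounded below by a positive constant.
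They proved that the free fractional Schr\"odinger equation is observable from $a$ in any positive time.
They also showed that the same is true with a bounded potential, provided \eqref{lowfreq} holds with $\|au\|_{L^2(\R^n)}$ in place of $\|u\|_{L^2(E)}$.
The set $\{a\ge c\}$ is thick for small $c>0$, so Corollary \ref{res} supplies this hypothesis.

We will deduce Theorem \ref{thick} from a local inequality. To state it, define
\[
w(x)=(1+|x|^2)^{-(n+\alpha)/2}.
\]
If $\int|u|w<\infty$, then $\Lambda u$ is a distribution.
We allow $u$ to take values in $\C$ or $\C^2$.
Such a function is called an $M$-solution in an open set $\Omega$ if the restriction of $\Lambda u$ to $\Omega$ is a locally integrable function and
\[
|\Lambda u|\le M|u|\qquad\text{almost everywhere in }\Omega.
\]
We will see that $M$-solutions are continuous in $\Omega$.

\begin{Theorem}\label{remez}
There are constants $C$ and $R_0>\sqrt n$ with the following property.
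Let $Q=[-\frac12,\frac12]^n$, and let $u$ be an $M$-solution in $B(0,R_0)$ which is not identically zero on $Q$. Set
\[
N=1+M^{2/\alpha}+\log^+\frac{\int|u|w}{\sup_Q|u|}.
\]
Then for every set $E\subset Q$ of positive measure,
\[
\sup_Q|u|\le (2/|E|)^{CN}\|u\|_{L^2(E)}.
\]
\end{Theorem}

For second order elliptic equations, an inequality of this type is due to Logunov--Malinnikova \cite{LoM}.
Theorem \ref{remez} has a qualitative consequence.

\begin{Corollary}\label{ucp}
Let $u$ be an $M$-solution in an open set $\Omega$.
Suppose that $u$ vanishes on a subset of $\Omega$ of positive measure, or that for some $x_0\in\Omega$ and all $k$,
\[
\int_{B(x_0,r)}|u|^2=O(r^k)\qquad\text{as }r\to0.
\]
Then $u=0$ almost everywhere in $\R^n$.
\end{Corollary}

Fall--Felli \cite{FF} proved such results for the equation $\Lambda u+Vu=0$ with a differentiable potential.
For potentials which are only bounded, R\"uland \cite{R} proved strong unique continuation when $\alpha\ge1/2$.
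Ghosh--R\"uland--Salo--Uhlmann \cite{GRSU} proved unique continuation from sets of positive measure in the same range.
In the usual notation $\alpha=2s$, this is the range $s\ge1/4$.
The restriction carries over to the uniqueness theorem of \cite{GRSU} for the fractional Calder\'on problem with one measurement and a bounded potential.
With Corollary \ref{ucp}, their argument applies to every order.

\begin{Corollary}\label{calderon}
Let $\Omega$ be a bounded open set and let $V_1,V_2\in L^\infty(\Omega)$.
Suppose that $u_1,u_2\in H^{\alpha/2}(\R^n)$ solve $(\Lambda+V_j)u_j=0$ in $\Omega$ and have the same nonzero restriction to $\R^n\setminus\overline\Omega$.
If $\Lambda u_1=\Lambda u_2$ on a nonempty open subset of $\R^n\setminus\overline\Omega$, then $V_1=V_2$ almost everywhere.
\end{Corollary}

The papers \cite{FF,R,GRSU} work with the Caffarelli--Silvestre extension.
Here we stay on $\R^n$.
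On each ball we write $u$ as a Riesz potential plus a holomorphic function, and we include the holomorphic part when measuring the size of $u$.
We prove a three ball inequality for this size by subtracting Taylor polynomials from the Riesz kernel.
That device is due to Sawyer \cite{Sa} and Jerison--Kenig \cite{JK}, and Seo \cite{Se1,Se2} applied it to unique continuation from open sets for fractional operators.
To pass from three balls to measurable sets, we adapt the induction of \cite{LoM}.

\section{Reductions}

We begin by showing that Theorem \ref{remez} implies Theorem \ref{thick}.
By scaling, we may take $L=1$.

First let $U\in L^2(\R^n)$ be an $M$-solution in all of $\R^n$. We claim that
\begin{equation}\label{homog}
\|U\|_{L^2(\R^n)}\le(2/\gamma)^{C(1+M^{2/\alpha})}\|U\|_{L^2(E)}.
\end{equation}
We separate good and bad cubes, as in \cite{K}.
For $k\in\Z^n$, let $Q_k=k+[-\frac12,\frac12]^n$ and $W_k=\int|U(x)|w(x-k)\,dx$.
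By the Cauchy--Schwarz inequality,
\[
\sum_kW_k^2\le C'\|U\|_{L^2(\R^n)}^2.
\]
So the cubes with $\|U\|_{L^2(Q_k)}^2> W_k^2/2C'$ carry at least half of $\|U\|_{L^2(\R^n)}^2$.
On each of them Theorem \ref{remez} applies with $N\le C(1+M^{2/\alpha})$, and $|E\cap Q_k|\ge\gamma$.
Summing over these cubes gives \eqref{homog}.

Now let $u\in H^\alpha(\R^n)$, $f=(\Lambda+V)u$, and $M=\|V\|_\infty$.
We will absorb $f$ into a second component.
The kernel of $e^{-t\Lambda}$ is nonnegative and bounded by $Ct(t^{1/\alpha}+|x|)^{-n-\alpha}$; see \cite{BG}.
Let $G=(\Lambda+1)^{-1}$ and fix an integer $k>n/\alpha$.
Then $G$ has a nonnegative kernel, and the kernel of
\[
G^k=\frac1{(k-1)!}\int_0^\infty t^{k-1}e^{-t}e^{-t\Lambda}\,dt
\]
is bounded by $C''w$. Define
\[
v=G\sum_{j=0}^{k-1}\big((1-V)G\big)^jf
\qquad\text{and}\qquad
\psi=C''(1+M)^k\,w*|f|.
\]
Both have $L^2$ norm at most $C(1+M)^k\|f\|_{L^2(\R^n)}$, and
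\[
|(\Lambda+V)(u-v)|=\big|\big((1-V)G\big)^kf\big|\le\psi.
\]
We also have $|\Lambda w|\le Cw$.
To see this, split the singular integral for $\Lambda w(x)$ at $|y-x|=(1+|x|)/2$.
Use Taylor's theorem on the inner part and the integrability of $w$ on the outer part.
It follows that $|\Lambda\psi|\le C\psi$.
Thus $U=(u-v,\psi)$ is an $(M+C)$-solution in $\R^n$, and \eqref{homog} gives Theorem \ref{thick}.

It remains to prove Theorem \ref{remez}.
An $M$-solution in one variable is also an $M$-solution when regarded as a function of two variables, and the corresponding integrals $\int|u|w$ are comparable.
So we assume that $n\ge2$ until the end of Section 4.
Then $\alpha<n$, and we can use the Riesz potential
\[
I\varphi(x)=c_{n,\alpha}\int|x-y|^{\alpha-n}\varphi(y)\,dy.
\]
If $\varphi$ is integrable with compact support, then $\Lambda I\varphi=\varphi$ and $\int|I\varphi|w\le C\|\varphi\|_{L^1}$.

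For $z\in\C^n$, write $z^2=\sum z_j^2$.
If $y\in\R^n\setminus\{0\}$ and $|z|\le|y|/3$, then $|(z-y)^2-|y|^2|\le\frac79|y|^2$.
Real powers of $(z-y)^2$ are therefore holomorphic in this region, and
\begin{equation}\label{kernel}
\Big|\big((z-y)^2\big)^{(\alpha-n)/2}\Big|\le C|y|^{\alpha-n}\qquad\text{for }|z|\le|y|/3.
\end{equation}

Fix an $M$-solution $u$ in $\Omega$ and let $g=\Lambda u$ on $\Omega$.
We only consider balls $B(x,r)$ whose closure lies in $\Omega$. Define
\[
h_{x,r}=u-I(\one_{B(x,r)}g)
\qquad\text{and}\qquad
D(x,r)=\{z\in\C^n:|z-x|<r/4\}.
\]

\begin{Lemma}\label{basic}
The restriction of $h_{x,r}$ to $B(x,r/4)$ extends holomorphically to $D(x,r)$, and
\begin{equation}\label{hbound}
\sup_{D(x,r)}|h_{x,r}|\le C(1+Mr^\alpha)\int|u(x+ry)|w(y)\,dy.
\end{equation}
After modification on a null set, $u$ is continuous in $\Omega$, and
\begin{equation}\label{ubound}
\sup_{B(x,r/8)}|u|\le C(1+Mr^\alpha)^{n/\alpha}\Big(r^{-n}\int_{B(x,r)}|u|+\sup_{D(x,r)}|h_{x,r}|\Big).
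\end{equation}
\end{Lemma}

\begin{proof}
By scaling, take $x=0$ and $r=1$, and write $h=h_{0,1}$.
Then $\Lambda h=0$ in $B(0,1)$ and $\int|h|w\le C(1+M)\int|u|w$.
A function with $\int|h|w<\infty$ and $\Lambda h=0$ in $B(0,1)$ is given by the Poisson formula of M. Riesz \cite{Ri}; see \cite{BB} for distributional solutions.
That is, after modification on a null set, for $|z|<\rho<1$,
\[
h(z)=c'_{n,\alpha}\int_{|y|>\rho}\Big(\frac{\rho^2-z^2}{|y|^2-\rho^2}\Big)^{\alpha/2}\big((z-y)^2\big)^{-n/2}h(y)\,dy.
\]
Average this over $\frac34\le\rho\le\frac78$.
Since $\alpha/2<1$, the averaged kernel is holomorphic in $z\in D(0,1)$ and is bounded there by $Cw(y)$.
This proves \eqref{hbound}.

Near any point of $\Omega$, we have now written $u$ as a smooth function plus $I(\one_Bg)$ for some ball $B$.
If $u\in L^p_{\mathrm{loc}}(\Omega)$, then so is $g$.
Young's inequality then gives $u\in L^q_{\mathrm{loc}}(\Omega)$ whenever $0\le\frac1p-\frac1q<\frac\alpha n$.
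After finitely many steps, $u$ is locally bounded, and hence continuous.

For $|y|<\frac14$, let $d(y)=\frac14-|y|$, and let $Z=\sup d(y)^n|u(y)|$.
Split the Riesz integral at distance $\delta=\varepsilon d(y)(1+M)^{-1/\alpha}$ from $y$, where $0<\varepsilon\le\frac12$. This gives
\[
|u(y)|\le\sup_{D(0,1)}|h|+CM\delta^\alpha d(y)^{-n}Z+CM\delta^{\alpha-n}\int_{B(0,1)}|u|.
\]
Here $M\delta^\alpha\le\varepsilon^\alpha$.
Multiply by $d(y)^n$, take the supremum, and choose $\varepsilon$ small enough to absorb the term containing $Z$.
This proves \eqref{ubound}.
\end{proof}

We measure the size of $u$ on $B(x,r)$ by
\[
S(x,r)=\sup_{B(x,r)}|u|+\sup_{D(x,r)}|h_{x,r}|.
\]
If $4|x-x'|+r'\le r$, then $B(x',r')\subset B(x,r)$ and $D(x',r')\subset D(x,r)$. Also
\[
h_{x',r'}=h_{x,r}+I(\one_{B(x,r)\setminus B(x',r')}g).
\]
So \eqref{kernel} shows that
\begin{equation}\label{mono}
S(x',r')\le C(1+Mr^\alpha)S(x,r)\qquad\text{if }4|x-x'|+r'\le r.
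\end{equation}
We will often use that $Mr^\alpha\le N$ whenever $N\ge1+r^2M^{2/\alpha}$.

Theorem \ref{remez} rests on two lemmas.
The first says that a bound for the growth of $S$ at one scale persists at all smaller scales.

\begin{Lemma}\label{growth}
There are constants $K\ge2$ and $C_1\ge1$ with the following property.
If $N\ge1+R^2M^{2/\alpha}$ and $S(x,R)\le e^NS(x,R/K)$, then
\[
S(x,\rho)\le(2\rho/r)^{C_1N}S(x,r)\qquad\text{for }0<r\le\rho\le R.
\]
\end{Lemma}

For a closed cube $Q$ with center $x_Q$ and diameter $d$, write $S_Q=S(x_Q,d)$.
We say that $Q$ is $N$-regular if $N\ge1+d^2M^{2/\alpha}$, the closed $3d$-neighborhood of $Q$ lies in $\Omega$, $S_Q>0$, and
\begin{equation}\label{regular}
S(x,\rho)\le(2\rho/r)^NS(x,r)\qquad\text{for }x\in Q,\quad 0<r\le\rho\le3d.
\end{equation}

\begin{Lemma}\label{sublevel}
There is a constant $\beta>0$ such that if $Q$ is $N$-regular and $t\ge0$, then
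\[
\big|\{x\in Q:|u(x)|<e^{-tN}S_Q\}\big|\le4e^{-\beta t}|Q|.
\]
\end{Lemma}

To see that these lemmas suffice, let $Q$, $u$, and $N$ be as in Theorem \ref{remez}.
Put $d=\sqrt n$ and $R_0=33Kd$.
For $x\in Q$, \eqref{mono} and Lemma \ref{basic} give
\[
S(x,3Kd)\le C(1+M)S(0,4Kd)\le C(1+M)^C\int|u|w\le e^{CN}\sup_Q|u|.
\]
Since $\sup_Q|u|\le S(x,3d)$, Lemma \ref{growth} shows that $Q$ is $CN$-regular.
Apply Lemma \ref{sublevel} with $4e^{-\beta t}=|E|/2$.
On at least half of $E$ we then have
\[
|u|\ge(|E|/8)^{CN/\beta}\sup_Q|u|,
\]
and Theorem \ref{remez} follows.
Lemma \ref{growth} is proved in Section 3 and Lemma \ref{sublevel} in Section 4.

\section{Proof of Lemma \ref{growth}}

For a function $F$ which is smooth near the origin, let $T_mF$ be the sum of the terms of degree less than $m$ in its Taylor series there.
We need a weighted estimate for the operators of Jerison--Kenig \cite{JK}.
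What matters is that its constant tends to zero as $m\to\infty$, however small $\alpha$ is.

\begin{Lemma}\label{carleman}
Let $m\ge1$ be an integer and let $\tau=m-\frac12$.
If $\varphi\in L^2(\R^n)$ has compact support in $\R^n\setminus\{0\}$, then
\[
\big\||x|^{-\tau-n/2}(1-T_m)I\varphi\big\|_{L^2(\R^n)}
\le Cm^{-\alpha/2}\big\||x|^{\alpha-\tau-n/2}\varphi\big\|_{L^2(\R^n)}.
\]
\end{Lemma}

\begin{proof}
Suppose that a sequence of functions supported in a fixed annulus converges in $L^2$.
Then their Riesz potentials converge in $L^2_{\mathrm{loc}}$, and the Taylor coefficients of these potentials at the origin converge.
So by Fatou's lemma, it is enough to treat finite sums of functions
\[
\varphi(r\omega)=f(r)Y(\omega),
\]
where $f\in C_0^\infty(0,\infty)$ and $Y$ belongs to an orthonormal basis of spherical harmonics.
The computation below shows that $(1-T_m)I$ preserves the factor $Y$.
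By orthogonality, we can consider a single term. Let $\ell$ be the degree of $Y$.

For $0<\Re a<n$, the Fourier transform of $r^{a-n}Y(\omega)$, defined with the kernel $e^{-2\pi ix\cdot\xi}$, is
\[
i^{-\ell}\pi^{n/2-a}\frac{\Gamma(\frac{\ell+a}2)}{\Gamma(\frac{\ell+n-a}2)}\,|\xi|^{-a}Y(\xi/|\xi|).
\]
See \cite[Chapter IV, Theorem 4.1]{SW}.
Using this twice, we find that for $\alpha-n<\Re z<0$,
\[
I(r^{z-\alpha}Y)=\mu_\ell(z)r^zY,
\qquad
\mu_\ell(z)=2^{-\alpha}\,\frac{\Gamma(\frac{\ell-z}2)}{\Gamma(\frac{\ell-z+\alpha}2)}\,
\frac{\Gamma(\frac{\ell+z+n-\alpha}2)}{\Gamma(\frac{\ell+z+n}2)}.
\]
In this strip the Riesz integral converges absolutely.
The Mellin transform
\[
\Phi(z)=\int_0^\infty r^{\alpha-z}f(r)\,\frac{dr}r
\]
is entire and decays rapidly in vertical strips.
For $\alpha-n<c<0$, Mellin inversion gives
\[
I\varphi(r\omega)=\frac{Y(\omega)}{2\pi i}\int_{\Re z=c}\mu_\ell(z)\Phi(z)r^z\,dz.
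\]
Move the contour to $\Re z=\tau$.
The poles which are crossed are the points $z=\ell+2j<m$ with $j=0,1,\ldots$, and their residues contribute multiples of the polynomials $r^{\ell+2j}Y(\omega)$.
The remaining integral is $O(r^\tau)$, so these polynomials add up to $T_mI\varphi$. Thus
\[
(1-T_m)I\varphi(r\omega)=\frac{Y(\omega)}{2\pi i}\int_{\Re z=\tau}\mu_\ell(z)\Phi(z)r^z\,dz.
\]
By Plancherel's theorem in the variable $\log r$, it remains to check that
\begin{equation}\label{multiplier}
|\mu_\ell(z)|\le Cm^{-\alpha/2}\qquad\text{for }\Re z=m-\tfrac12,
\end{equation}
uniformly in $\ell$.

Write $s=\alpha/2$. Stirling's formula gives
\begin{equation}\label{stirling}
|\Gamma(\zeta)/\Gamma(\zeta+s)|\le C|\zeta|^{-s}\qquad\text{for }\Re\zeta\ge\tfrac14.
\end{equation}
So the second quotient in $\mu_\ell(z)$ is $O(m^{-s})$.
The first quotient is $\Gamma(\zeta)/\Gamma(\zeta+s)$ with $\zeta=(\ell-z)/2$, and the distance from $\Re\zeta$ to the integers is exactly $\frac14$.
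If $\Re\zeta>0$, this quotient is bounded by \eqref{stirling}.
If $\Re\zeta<0$, the reflection formula gives
\[
\frac{\Gamma(\zeta)}{\Gamma(\zeta+s)}=\frac{\sin\pi(\zeta+s)}{\sin\pi\zeta}\cdot\frac{\Gamma(1-s-\zeta)}{\Gamma(1-\zeta)}.
\]
The quotient of sines is bounded on these lines, and the last factor is bounded by \eqref{stirling}.
This proves \eqref{multiplier}.
\end{proof}

By translation, we can take $x=0$ in Lemma \ref{growth}.
For the rest of this section we write $B_r$, $D_r$, $h_r$, and $S(r)$, omitting the center.
Lemma \ref{growth} will follow from a three ball inequality.

\begin{Lemma}\label{three}
There are constants $C_0\ge2$ and $A\ge1$ with the following property.
If $m\ge C_0(1+R^2M^{2/\alpha})$ is an integer and $\tau=m-\frac12$, then
\[
S(\rho)\le(A\rho/r)^\tau S(r)+(A\rho/R)^\tau S(R)\qquad\text{for }0<r\le\rho\le R.
\]
\end{Lemma}

\begin{proof}
The hypothesis gives $MR^\alpha\le(m/C_0)^{\alpha/2}\le m$. Set
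\[
Z=r^{-\tau}S(r)+R^{-\tau}S(R).
\]
Since $m\le2\tau$, it suffices to show that
\begin{equation}\label{goal}
S(\rho)\le C^m\rho^\tau Z.
\end{equation}
For $\rho\ge R/16$ this follows from \eqref{mono}. So we can assume $r<R/16$.

Write $g_{a,b}=\one_{B_b\setminus B_a}g$, and define
\[
X=\big\||x|^{-\tau-n/2}u\big\|_{L^2(B_R\setminus B_r)}.
\]
We first bound $X$. Since $h_r=Ig_{r,R}+h_R$, we have
\begin{equation}\label{split}
u=(1-T_m)Ig_{r,R}+I(\one_{B_r}g)+T_mh_r+(1-T_m)h_R.
\end{equation}
By Cauchy's estimates on complex lines through the origin, the homogeneous term of degree $k$ in the Taylor series of $h_r$ is at most $(4|z|/r)^kS(r)$ in modulus.
The same holds with $R$ in place of $r$.
So for $r\le|x|\le R/8$,
\begin{gather*}
|I(\one_{B_r}g)(x)|\le CmS(r),\qquad |T_mh_r(x)|\le2(4|x|/r)^{m-1}S(r),\\
|(1-T_m)h_R(x)|\le2(4|x|/R)^mS(R).
\end{gather*}
As $\tau$ lies halfway between $m-1$ and $m$, the weighted norms of these three terms over $B_{R/8}\setminus B_r$ are at most $C^mZ$.
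The region $B_R\setminus B_{R/8}$ also contributes at most $C^mZ$ to $X$, because $|u|\le S(R)$ there.
Applying Lemma \ref{carleman} to the first term of \eqref{split}, we obtain
\[
X\le Cm^{-\alpha/2}MR^\alpha X+C^mZ.
\]
If $C_0$ is large, the coefficient of $X$ on the right is at most $\frac12$.
Since $X$ is finite,
\begin{equation}\label{Xbound}
X\le C^mZ.
\end{equation}

Next we bound the holomorphic part. For $r\le\rho\le R/2$, the identities
$h_\rho=h_r-Ig_{r,\rho}=h_R+Ig_{\rho,R}$ give
\[
h_\rho=T_mh_r+(1-T_m)h_R-T_mIg_{r,\rho}+(1-T_m)Ig_{\rho,R}.
\]
On $D_\rho$, the first two terms are bounded by $m(\rho/r)^{m-1}S(r)$ and $2(\rho/R)^mS(R)$.
By \eqref{kernel}, the homogeneous term of degree $k$ in the Taylor series of the Riesz kernel is at most $C|y|^{\alpha-n}(3\rho/4|y|)^k$ on $D_\rho$.
Sum this over $k<m$ when $|y|<\rho$, and over $k\ge m$ when $|y|\ge\rho$.
It follows that the last two terms are bounded on $D_\rho$ by
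\[
CMR^\alpha\int_{B_R\setminus B_r}\Big(\frac\rho{|y|}\Big)^\tau
\min\Big(\frac{|y|}\rho,\frac\rho{|y|}\Big)^{1/2}|u(y)|\,\frac{dy}{|y|^n}.
\]
By the Cauchy--Schwarz inequality, this is at most $Cm\rho^\tau X$.
We also have $\rho^{-n}\int_{B_\rho}|u|\le CS(r)+C\rho^\tau X$.
Together with \eqref{Xbound}, these estimates yield
\[
\rho^{-n}\int_{B_\rho}|u|+\sup_{D_\rho}|h_\rho|\le C^m\rho^\tau Z\qquad\text{for }r\le\rho\le R/2.
\]
For $\rho\le R/16$, use this at the radii $\rho$ and $8\rho$, and apply \eqref{ubound} at radius $8\rho$.
This gives \eqref{goal}.
\end{proof}

We can now prove Lemma \ref{growth}.
Take $K=e^2A$ and $m=\lceil C_0N\rceil$, so that $N\le\tau\le CN$.
Suppose first that $r\le R/K$.
Lemma \ref{three} with $\rho=R/K$, and the hypothesis on $S(R)$, give
\[
S(R/K)\le e^{-2\tau}(R/r)^\tau S(r)+e^{N-2\tau}S(R/K).
\]
Since $e^{N-2\tau}\le\frac12$, the last term can be absorbed. Therefore
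\[
S(R)\le e^NS(R/K)\le(R/r)^\tau S(r).
\]
Inserting this in Lemma \ref{three} gives $S(\rho)\le2(A\rho/r)^\tau S(r)$ for $r\le\rho\le R$.
If instead $r>R/K$, two applications of \eqref{mono} give
\[
S(\rho)\le CNS(R)\le CNe^NS(R/K)\le CN^2e^NS(r).
\]
In both cases the conclusion holds if $C_1$ is large.

\section{End of Proof of Theorem \ref{remez}}

What is left is Lemma \ref{sublevel}.
Let $Q$ be an $N$-regular cube of diameter $d$.
By \eqref{mono} and \eqref{regular},
\begin{equation}\label{compare}
e^{-CN}S_Q\le S(x,d)\le e^{CN}S_Q\qquad\text{for }x\in Q.
\end{equation}
Divide $Q$ into $J^n$ equal cubes $q$, where $J$ will be a large constant.
By \eqref{regular} and \eqref{compare},
\begin{equation}\label{child}
S_q\ge(2J)^{-N}e^{-CN}S_Q.
\end{equation}
In particular, each $q$ is $N$-regular.
We will show that one of these cubes is better than $Q$.
The first step is to see that $S_Q$ is controlled by the values of $u$ on $Q$.

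\begin{Lemma}\label{real}
If $Q$ is $N$-regular, then $\sup_Q|u|\ge e^{-CN}S_Q$.
\end{Lemma}

\begin{proof}
Take the center of $Q$ to be the origin and omit it from the notation.
Let $B_r$ be the ball inscribed in $Q$, and let $\varepsilon=\sup_{B_r}|u|$.
By its definition, $|h_r|\le CN\varepsilon$ on the real ball $B_r$.
On $D_r$ we have $|h_r|\le S(r)$.

Let $z=a+ib\in D_{r/4}$, with $a,b\in\R^n$ and $b\ne0$. The function
\[
\zeta\mapsto\log\big|h_r(a+\zeta b/|b|)\big|
\]
is subharmonic near the disc $|\zeta|\le r/8$, and real values of $\zeta$ correspond to real points.
Since $|b|\le r/16$, the diameter of the upper half disc has harmonic measure at least $\theta$ at $\zeta=i|b|$, for an absolute constant $0<\theta<1$.
The two constants theorem gives
\[
\sup_{D_{r/4}}|h_r|\le(CN\varepsilon)^\theta S(r)^{1-\theta}.
\]
By \eqref{kernel}, we have $|h_{r/4}-h_r|\le CN\varepsilon$ on $D_{r/4}$.
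Since $\varepsilon\le S(r)$, it follows that
\[
8^{-N}S(r)\le S(r/4)\le CN\varepsilon^\theta S(r)^{1-\theta}.
\]
By \eqref{regular}, $S(r)\ge e^{-CN}S_Q>0$. Hence $\varepsilon\ge e^{-CN}S_Q$.
\end{proof}

The next lemma plays the role of the hyperplane lemma of Logunov \cite{Lo}.

\begin{Lemma}\label{better}
There are constants $N_0\ge1$, $J$, and $c>0$ with the following properties.
If $Q$ is $N$-regular and $N\ge N_0$, then one of the $J^n$ subcubes is $(N/2)$-regular.
If $Q$ is $N_0$-regular, then $|u|\ge cS_Q$ throughout one of the subcubes.
\end{Lemma}

\begin{proof}
Let $x_0$ be a point where $|u|$ attains its maximum over $Q$, and let $q$ be a subcube containing $x_0$.
Its diameter is $\delta=d/J$. Set
\[
\eta=\frac1{2C_1},\qquad N_0=\frac2\eta,\qquad R_*=d\sqrt{\eta/2}.
\]
If $N\ge N_0$, then
\begin{equation}\label{threshold}
1+R^2M^{2/\alpha}\le\eta N\qquad\text{for }R\le R_*.
\end{equation}
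Fix $x\in q$. For $\delta\le r\le d$ we have $S(x,r)\ge|u(x_0)|$.
So \eqref{mono}, \eqref{compare}, and Lemma \ref{real} give
\[
S(x,R_*)\le e^{C_2N}S(x,r)\qquad\text{for }\delta\le r\le d,
\]
where $C_2$ does not depend on $J$.
Fix an integer $p\ge C_2/\eta$, and take $J$ so large that $R_*K^{-p}\ge3\delta$.
By the pigeonhole principle, one of the radii $R=R_*K^{-i}$ with $0\le i<p$ satisfies
\[
S(x,R)\le e^{\eta N}S(x,R/K).
\]
By \eqref{threshold}, Lemma \ref{growth} applies with $\eta N$ in place of $N$. It gives
\[
S(x,\rho)\le(2\rho/r)^{N/2}S(x,r)\qquad\text{for }0<r\le\rho\le3\delta.
\]
This holds for every $x\in q$, and \eqref{threshold} also gives $1+\delta^2M^{2/\alpha}\le N/2$.
So $q$ is $(N/2)$-regular.

Now suppose $N=N_0$. On $B(x_0,d/8)$ we write
\[
u=h_{x_0,d}+I(\one_{B(x_0,d)}g).
\]
The first term is Lipschitz by Cauchy's estimates.
The second is H\"older continuous of order $\alpha/2$, because $g$ is bounded.
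With \eqref{compare}, this gives
\[
|u(x)-u(x_0)|\le C\big(|x-x_0|/d\big)^{\alpha/2}S_Q\qquad\text{for }|x-x_0|\le d/8.
\]
By Lemma \ref{real}, $|u(x_0)|\ge2cS_Q$ for some $c>0$ independent of $J$.
Increasing $J$ if necessary, we get $|u|\ge cS_Q$ on $q$.
\end{proof}

\subsection*{The induction of Logunov--Malinnikova \cite{LoM}}

For $N\ge1$ and $t\in\R$, let $\sigma(N,t)$ be the supremum of
\[
|Q|^{-1}\big|\{x\in Q:|u(x)|<e^{-tN}S_Q\}\big|
\]
over all $M$, all $M$-solutions $u$, and all $N$-regular cubes $Q$.
Now that $J$ is fixed, \eqref{child} gives $S_q\ge e^{-C_3N}S_Q$ for a constant $C_3>0$.
We can assume that $e^{-C_3N_0}\le c$.
Let $\kappa=J^{-n}$ and $N_j=2^jN_0$.
Lemma \ref{better} shows that for $t\ge C_3$ and $j\ge1$,
\begin{align}
\sigma(N_0,t)&\le(1-\kappa)\,\sigma(N_0,t-C_3),\label{rec0}\\
\sigma(N_j,t)&\le(1-\kappa)\,\sigma(N_j,t-C_3)+\kappa\,\sigma\big(N_{j-1},2(t-C_3)\big).\label{rec1}
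\end{align}
Define $\beta_0>0$ by $e^{-\beta_0C_3}=1-\kappa/2$. We claim that
\begin{equation}\label{decay}
\sigma(N_j,t)\le4e^{-\beta_0t}
\end{equation}
for all $j\ge0$ and all $t$.
We argue by induction on $j$, and for fixed $j$ by induction on $t$ in steps of length $C_3$.
If $4e^{-\beta_0t}\ge1$, there is nothing to prove.
Otherwise $e^{-\beta_0(t-C_3)}\le\frac12$, and in particular $t>C_3$.
Then \eqref{rec0} or \eqref{rec1} gives
\[
\sigma(N_j,t)\le4e^{-\beta_0(t-C_3)}\Big(1-\kappa+\frac\kappa2\Big)=4e^{-\beta_0t}.
\]
This proves \eqref{decay}.

Finally, an $N$-regular cube is $N_j$-regular for some $j$ with $N\le N_j\le2N_0N$.
So Lemma \ref{sublevel} holds with $\beta=\beta_0/2N_0$.
This finishes the proofs of Theorem \ref{remez} and Theorem \ref{thick}.

\section{Proof of Corollaries \ref{ucp} and \ref{calderon}}

In this section $n\ge1$ is arbitrary.
We need the antilocality of $\Lambda$, which goes back to Riesz \cite{Ri}; see also \cite{GSU}.
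We include the short proof for the class of functions used here.

\begin{Lemma}\label{antilocal}
Suppose $\int|u|w<\infty$.
If $u$ and $\Lambda u$ both vanish on a nonempty open set, then $u=0$ almost everywhere.
\end{Lemma}

\begin{proof}
We may assume that the open set contains the origin.
For $x$ near the origin, a multi-index $\nu$, and an integer $k\ge|\nu|$, define
\[
F_{\nu,k}(x)=\int u(y)\,(y-x)^\nu\,|y-x|^{-n-\alpha-2k}\,dy.
\]
The function $F_{0,0}$ is a multiple of $\Lambda u$, so it vanishes.
Since $\Delta F_{0,k}$ is a nonzero multiple of $F_{0,k+1}$, every $F_{0,k}$ vanishes.
The identity
\[
\partial_jF_{\nu,k}=-\nu_jF_{\nu-e_j,k}+(n+\alpha+2k)F_{\nu+e_j,k+1}
\]
and induction on $|\nu|$ then show that every $F_{\nu,k}$ vanishes.
The image of the measure $u(y)|y|^{-n-\alpha}\,dy$ under the map $y\mapsto y/|y|^2$ is finite and has compact support.
Its moments are the numbers $F_{\nu,|\nu|}(0)$, so it is zero.
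\end{proof}

To prove Corollary \ref{ucp}, take as the origin either a density point in $\Omega$ of the zero set or the point $x_0$.
After a dilation, we can assume $B(0,R_0)\subset\Omega$.
Suppose that $u$ is not identically zero on $Q=[-\frac12,\frac12]^n$.
Then the number $N$ in Theorem \ref{remez} is finite.
In the first case, the choice $E=\{x\in Q:u(x)=0\}$ gives a contradiction.
In the second case, we get a contradiction by taking $E=B(0,r)$ and letting $r\to0$.
So $u$ vanishes on $Q$.
Then $\Lambda u$ vanishes in the interior of $Q$, and Lemma \ref{antilocal} shows that $u=0$.

For Corollary \ref{calderon}, we follow \cite{GRSU}.
Lemma \ref{antilocal} applied to $u_1-u_2$ shows that $u_1=u_2$.
Hence $(V_1-V_2)u_1=0$ almost everywhere in $\Omega$.
The function $u_1$ is a $\|V_1\|_\infty$-solution in $\Omega$, and it is not identically zero on $\R^n$.
By Corollary \ref{ucp}, it is nonzero almost everywhere in $\Omega$.
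Therefore $V_1=V_2$ almost everywhere.

\end{document}
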